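\documentclass[10pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\CC}{{\mathfrak C}}
\newcommand{\db}{\bar\partial}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\eu}{eu}
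\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title{Convolution purity for Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Introduction}

Let $f:M \to B$ be a smooth family of complex tori of dimension $g$,
and let $M^\vee \to B$ be the dual family. The Fourier--Mukai
transform turns the tensor product on $M$ into the convolution on
$M^\vee$. The kernel $\K$ of the convolution is the structure sheaf
of the graph of the group law. Up to a factor which comes from $B$,
its Mukai vector $v(\K)$ is therefore concentrated in one degree.
This is why the Fourier transform on cohomology exchanges the cup
product and the Pontryagin product \cite{B}.

D.~Maulik, J.~Shen and Q.~Yin \cite{MSY1,MSY2} have introduced a
class of fibrations with singular fibers, the {\em dualizable abelian
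fibrations}, for which the Fourier--Mukai transform and the kernel
$\K$ still exist. They say that {\em convolution purity} holds if,
for some choice of the dual, $v(\K)$ becomes homogeneous after a
twist by an invertible class on $M^\vee$. This can fail already for
compactified Jacobians of curves with at most one node, as one sees
from \cite{BMSY} and \cite[Theorem 0.6]{MSY2}. They conjecture that
it never fails when $M$ is holomorphic symplectic and $f$ is
Lagrangian \cite[Conjecture 0.5]{MSY2}.

In this paper we prove the conjecture. We show in
Theorem~\ref{main} that for every choice of the dual fibration and of
the Poincar\'e object, there is a class $\lambda \in H^2(M^\vee,\Q)$
such that
$$
v(\K) = [\K] \cup \exp(\lambda_1 + \lambda_2 - \lambda_3).
$$
Here $[\K]$ is the class of the support of $\K$, counted with
multiplicities, and the $\lambda_i$ are the pullbacks of $\lambda$
to $(M^\vee)^3$. Thus the whole Mukai vector is determined by a cycle
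and one class of degree $2$. The base need not be compact, Stein or
algebraic, and the Poincar\'e object need not be a sheaf.

In \cite{MSY2} the conjecture is proved for a range of examples,
notably for compactified Jacobians of integral locally planar curves.
The general plan that we follow is also proposed there: one should
quantize $\K$, and then apply a vanishing theorem of V.~Baranovsky
and V.~Ginzburg which comes from the algebraic index theorem
\cite{BNT}. The difficulty is to produce a quantization when nothing
is known about $\K$ on the singular fibers.

We do this by deforming $M$ first. We show that every Lagrangian
fibration has a formal twistor deformation, with no assumption on
$H^2(M,\calo_M)$. This deformation is commutative, so the tensor
product survives it. We then carry it across the Fourier--Mukai
transform, and prove that the resulting deformation of $M^\vee$ is
symplectic at every point. In general it is only a curved
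deformation, not a sheaf of algebras. We therefore include a proof of
the vanishing theorem in the form that we need.

The first two steps have well-known relatives. Twistor deformations
were constructed by D.~Kaledin \cite{Ka} under a vanishing assumption
on the cohomology of $\calo$, and by N.~Hitchin \cite{H} for compact
K\"ahler manifolds. The transport of deformations along an
equivalence is due to Y.~Toda \cite{To} at first order. At all orders
it is due to D.~Arinkin, J.~Block and T.~Pantev \cite{ABP}, for
kernels which are sheaves. The expectation that twistor deformations
are Fourier dual to quantizations is familiar from the classical
limit of the geometric Langlands correspondence, see \cite{DP}.

As applications, we show that the dual fibration is again Lagrangian,
and that the cup product on $M$ is Fourier dual to the product on
$M^\vee$ defined by the cycle $[\K]$ alone.

\section{Statements and preliminaries.}

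We work with complex manifolds, and we write $D^b(X)$ for the derived
category of $\calo_X$-modules with bounded coherent cohomology.
Pullbacks and tensor products of its objects are derived. We denote
the dual fibration by $Y$, and we fix the following data.

\begin{enumerate}
\item[(A)] A proper surjective map $f:M \to B$ of connected manifolds
of dimensions $2g$ and $g$, and a holomorphic symplectic form
$\sigma$ on $M$. Over a dense Zariski open subset $U \subset B$, the
map $f$ is smooth and its fibers are Lagrangian tori. The map $f$ is
K\"ahler: there is a closed real $(1,1)$-form $\omega$ on $M$ which,
locally over $B$, becomes a K\"ahler form after adding the pullback
of a K\"ahler form.

\item[(B)] A proper map $f^\vee:Y \to B$ from a connected manifold of
dimension $2g$, and an object $\PP \in D^b(Y \times M)$ supported on
$Y \times_B M$. It has a two-sided inverse $\PP^{-1}$ for the
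composition of kernels, supported on $M \times_B Y$. For $y$ in a
dense open subset of $Y$, the restriction $\PP_y \in D^b(M)$ is a
line bundle on a smooth fiber of $f$.
\end{enumerate}

Let $\PP_1$, $\PP_2$ be the two pullbacks of $\PP$ to $Y \times Y
\times M$. The {\em convolution kernel} $\K \in D^b(Y^3)$ is defined
by
\begin{equation}\label{defK}
\PP \circ \K \cong \PP_1 \otimes \PP_2,
\end{equation}
where the composition is taken along the third factor of $Y^3$. It is
supported on $Z = Y \times_B Y \times_B Y$. Our last assumption is

\begin{enumerate}
\item[(C)] The support of $\K$ has dimension at most $3g$.
\end{enumerate}

For an object $\F \in D^b(X)$ supported on a closed subset $S$, the
Mukai vector is $v(\F) = \ch_S(\F) \cup \sqrt{\td(T_X)} \in
H^*_S(X,\Q)$, where $\ch_S$ is the localized Chern character. By (C),
the class $v(\K) \in H^*_Z(Y^3,\Q)$ vanishes in degrees less than
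$6g$. Its component of degree $6g$ is the class $[\K]$ of the
$3g$-dimensional cycle of $\K$. For a class $\lambda$ on $Y$, we put
$\delta\lambda = \lambda_1 + \lambda_2 - \lambda_3$.

\begin{theorem}\label{main}
Assume {\rm (A)}, {\rm (B)} and {\rm (C)}. Then there exists a class
$\lambda \in H^2(Y,\Q)$ such that
$$
v(\K) = [\K] \cup \exp(\delta\lambda) \quad\text{in } H^*_Z(Y^3,\Q).
$$
\end{theorem}

\begin{remark}
A Lagrangian dualizable abelian fibration in the sense of
\cite[Definition 2.2]{MSY2} satisfies our assumptions, once its
kernels are pushed forward to the absolute products. Indeed, (B)
follows from Axioms A and C of that paper, and (C) is Axiom D. Axioms
B and C+ are not needed. Convolution purity
\cite[Definition 0.4]{MSY2} asks for a class $\eta \in 1 +
\bigoplus_{i>0} H^{2i}(Y,\Q)$ such that $\eta_1\eta_2\eta_3^{-1} \cup
v(\K)$ lies in $H^{6g}_Z(Y^3,\Q)$. The class $\eta = \exp(-\lambda)$
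has this property, so Theorem~\ref{main} proves
\cite[Conjecture 0.5]{MSY2}.
\end{remark}

We will solve several systems of equations in formal power series in
a variable $t$. Each time, the induction step is the following
statement, which only says that the cone of a quasiisomorphism is
acyclic.

\begin{lemma}\label{cone}
Let $\chi:C \to C'$ be a quasiisomorphism of complexes. Assume that
$x \in C^{n+1}$ and $x' \in C'^{\,n}$ satisfy $dx = 0$ and $dx' =
\chi(x)$. Then there exist $z \in C^n$ and $z' \in C'^{\,n-1}$ such
that $x = dz$ and $x' = \chi(z) + dz'$. \qed
\end{lemma}

We describe deformations by Dolbeault forms, as in \cite{Bl}. For a
manifold $X$, let $A(X) = \bigoplus_q A^{0,q}(X)$. Let $\CC^{n,q}(X)$
be the space of smooth $(0,q)$-forms with values in the sheaf of
holomorphic polydifferential operators in $n \geq 0$ arguments which
vanish when one of the arguments is $1$. Such forms act as
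multilinear operators on $A(X)$. They form a subcomplex $\CC(X)$ of
the Hochschild cochain complex of the dg algebra $(A(X),\db)$, graded
by $n+q$ and closed under the Gerstenhaber bracket. The
Hochschild--Kostant--Rosenberg embedding
\begin{equation}\label{hkr}
\bigoplus_{n,q} A^{0,q}(X,\Lambda^nT_X) \longrightarrow \CC(X)
\end{equation}
is a quasiisomorphism. We use the Koszul sign rule throughout.

\begin{defn}
A {\em deformation} of $X$ is an element $\mu = (m,\phi,R) \in
t\,\CC^2(X)[[t]]$, with components of types $(2,0)$, $(1,1)$ and
$(0,2)$, such that
\begin{enumerate}
\item the product $a \star b = ab + m(a,b)$ on $A(X)[[t]]$ is
associative,
\item the operator $D = \db + \phi$ is a derivation of this product,
\item $D^2 = [R,-]_\star$ and $DR = 0$.
\end{enumerate}
It is {\em commutative} if $m = 0$ and $R = 0$. The skew-symmetric
part of $m/t \bmod t$ is a holomorphic Poisson bivector, and $\mu$ is
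{\em symplectic} if this bivector is everywhere non-degenerate.
\end{defn}

The opposite deformation $\mu^\op$ has the opposite product, the same
$D$, and curvature $-R$. Deformations $\mu$ of $X$ and $\mu'$ of $X'$
give a deformation $\mu \boxtimes \mu'$ of $X \times X'$, with
product $\star \otimes \star'$, derivation $D + D'$ and curvature $R
+ R'$.

Recall that a {\em cohesive module} is a graded smooth vector bundle
of finite total rank with a flat $\db$-superconnection. Its Dolbeault
complex is an object of $D^b(X)$. The complexes of morphisms between
cohesive modules compute the $\Ext$ groups, and their pullbacks and
tensor products compute the derived ones. Every object of $D^b(X)$ is
represented by a cohesive module on each relatively compact open
subset. For these facts see \cite{Bl}, \cite{BSW}, and
\cite[Section 8]{CHL} for the non-compact case.

We prefer to work with matrices. By a {\em model} of $\F \in D^b(X)$
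we mean a pair $(E,\alpha_0)$ of the following kind. The graded
vector space $E$ is bounded from above and finite-dimensional in each
degree. The matrix $\alpha_0 \in A(X,\End E)$ has total degree $1$,
and $\db + \alpha_0$ is a flat superconnection, homotopy equivalent
to a cohesive module which represents $\F$.

Every cohesive module has a model. Going down in $i$, choose a smooth
bundle $G$ whose sum with the term of degree $i$ is trivial, and
choose a $(0,1)$-connection $\nabla$ on $G$. Then add the
contractible module $G \oplus G$, placed in degrees $i-1$ and $i$,
with differential $(x,x') \mapsto (-\nabla x - \nabla^2x',\, x +
\nabla x')$.

\begin{defn}
A {\em quantization} of $\F \in D^b(X)$ over a deformation $\mu$ is a
model $(E,\alpha_0)$ of $\F$ together with a matrix $\alpha \in
A(X,\End E)[[t]]$ of degree $1$ such that $\alpha \equiv \alpha_0
\bmod t$ and
$$
F(\alpha) := R + D\alpha + \alpha \star \alpha = 0.
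$$
\end{defn}

For any matrix $\alpha$ of degree $1$, the axioms of a deformation
give the Bianchi identity
\begin{equation}\label{bianchi}
DF(\alpha) + [\alpha,F(\alpha)]_\star = 0.
\end{equation}

\begin{lemma}\label{char}
Let $(E,\alpha_0)$ be a model of $\PP$. Let a cochain $c \in
\CC^{n,q}(Y)$ act on forms on $Y \times M$ through the variables of
$Y$, and put $\chi(c) = c(\alpha_0,\dots,\alpha_0)$. Then
$$
\chi:\CC(Y) \to \big(A(Y \times M,\End E),\ \db + [\alpha_0,-]\big)
$$
is a quasiisomorphism.
\end{lemma}

\begin{proof}
The map $\chi$ is a map of complexes because $\db\alpha_0 +
\alpha_0^2 = 0$. Its composition with \eqref{hkr} sends $\gamma \in
A^{0,q}(Y,\Lambda^nT_Y)$ to a non-zero constant multiple of $\gamma
\ctr (\partial_Y\alpha_0)^n$. Up to sign, $\partial_Y\alpha_0$
represents the $\Omega^1_Y$-component of the Atiyah class $\At(\PP)$.
This component is obtained by composing $\PP$ with the universal
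Atiyah class $\calo_\Delta \to \Delta_*\Omega^1_Y[1]$. Contraction
with the powers of the universal class is an isomorphism $\bigoplus
H^q(Y,\Lambda^nT_Y) \cong \Ext^*_{Y \times
Y}(\calo_\Delta,\calo_\Delta)$, see \cite{BF}. Since $\PP$ is
invertible, composition with $\PP$ is an isomorphism from the latter
group onto $\Ext^*(\PP,\PP)$.
\end{proof}

For a $(1,0)$-form $\xi$ on $B$, define a $(1,0)$-vector field
$H_\xi$ on $M$ by $H_\xi \ctr \sigma = f^*\xi$. Since the general
fiber is Lagrangian, we have
\begin{equation}\label{lagr}
df(H_\xi) = 0, \qquad \sigma(H_\xi,H_{\xi'}) = 0
\end{equation}
over $U$, hence everywhere. Let
$$
\rho_0:\bigoplus_{p,q}A^{p,q}(B) \to A(M)
$$
be the algebra map which is $f^*$ on $(0,q)$-forms and sends a
$(1,0)$-form $\xi$ to $-H_\xi \ctr \omega$. It preserves the total
degree and commutes with $\db$. The next lemma is a theorem of
D.~Matsushita \cite{Ma}; see \cite{S} for the K\"ahler case. We
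recall the argument, since we need this particular map.

\begin{lemma}\label{mats}
The map $\rho_0$ is a quasiisomorphism with respect to $\db$.
\end{lemma}

\begin{proof}
Both sides are global sections of bounded complexes of fine sheaves
on $B$. So we have to show that the induced maps $\Omega^p_B \to
R^pf_*\calo_M$ are isomorphisms. Over $U$ this holds because $\omega$
is a K\"ahler form on each fiber. The form $\sigma^g$ identifies
$\calo_M$ with $\Omega_M^{2g}$, and fiber integration gives a map
$R^gf_*\calo_M \to \Omega^g_B$. For a holomorphic $g$-form $\xi$ we
have $\sigma^g \wedge \rho_0(\xi) = \pm f^*\xi \wedge \omega^g$. Hence
the composition $\Omega^g_B \to R^gf_*\calo_M \to \Omega^g_B$ is a
non-zero constant. Multiplying by $\rho_0(\Omega_B^{g-p})$ and
integrating, we get a left inverse to $\Omega^p_B \to R^pf_*\calo_M$.
The complementary summand vanishes on $U$. It is zero, because
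$R^pf_*\Omega^{2g}_M$ is torsion free by a theorem of K.~Takegoshi
\cite{T}.
\end{proof}

Finally, we recall the index theorem. Let $X$ be a manifold of
dimension $2d$. By a {\em symplectic star algebra} on $X$ we mean a
sheaf $\A$ of $\C[[t]]$-algebras which deforms $\calo_X$ and is
locally given by a holomorphic star product with non-degenerate
Poisson bracket. It has a characteristic class $\theta(\A) \in
H^2(X,\C((t)))$, the curvature of a Fedosov connection \cite{NT}.
This class is additive for external products, and $\theta(\A^\op) =
-\theta(\A)$. A perfect complex $\N$ of right $\A$-modules supported
on a closed subset $S$ has an Euler class $\eu(\N) \in
H^0_S(X,C_\bullet(\A))$, where $C_\bullet$ is the Hochschild chain
complex. The Euler class is compatible with inverse images and with
extension of scalars.

\begin{theorem}[Bressler--Nest--Tsygan \cite{BNT}]\label{bnt}
The trace density morphism $C_\bullet(\A[t^{-1}]) \to \C((t))_X[2d]$
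sends $\eu(\N)$ to the component of degree $2d$ of the class
$$
v(\N \otimes_\A \calo_X) \cup \exp\theta(\A) \in H^*_S(X,\C((t))).
$$
\end{theorem}

The class $\sqrt{\td(T_X)}$ is denoted by $\hat A(T_X)$ in \cite{BNT}.
We absorb the universal constants and signs into the trace density
and into $\theta$.

\section{Proofs.}

We begin by removing two minor difficulties: the non-compactness of
$B$, and the rationality of $\lambda$.

\begin{lemma}\label{redu}
Assume that for every connected relatively compact open subset $B'
\subset B$, with preimage $Y' \subset Y$, the equality of
Theorem~\ref{main} holds on $(Y')^3$ for some $\lambda \in
H^2(Y',\C((t)))$. Then Theorem~\ref{main} holds.
\end{lemma}

\begin{proof}
Let $v_j$ be the component of $v(\K)$ of degree $6g+2j$. The required
equality is equivalent to the system
\begin{equation}\label{lin}
(j+1)v_{j+1} = v_j \cup \delta\lambda, \qquad j \geq 0.
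\end{equation}
It is linear in $\lambda$, and the classes $v_j$ are rational. A
$\Q$-linear retraction $\C((t)) \to \Q$ therefore takes solutions to
rational solutions.

Choose an exhaustion $B_1 \Subset B_2 \Subset \dots$ of $B$ by
connected open subsets, with preimages $Y_i \subset Y$. The rational
solutions over $B_i$ form a non-empty affine subspace $\Lambda_i
\subset H^2(Y_i,\Q)$. For $i' > i$, the image of $\Lambda_{i'}$ in
$\Lambda_i$ is finite-dimensional, since $Y_i \Subset Y_{i'}$. Hence
these images stabilize, and $\varprojlim \Lambda_i$ is non-empty.
Rational cohomology of pairs is dual to homology, so it takes
increasing unions of open pairs to inverse limits. Thus an element of
$\varprojlim \Lambda_i$ is a class on $Y$ which satisfies
\eqref{lin}.
\end{proof}

Next we construct the twistor deformation. As in \cite{BDV}, we obtain
the new complex structure as the kernel of a closed $2$-form.

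\begin{lemma}\label{twistor}
The manifold $M$ has a commutative deformation $\nu = (0,\phi,0)$ with
$\phi = t\kappa + \dots \in tA^{0,1}(M,T_M)[[t]]$, such that $\kappa
\ctr f^*\xi = \rho_0(\xi)$ for every $(1,0)$-form $\xi$ on $B$.
\end{lemma}

\begin{proof}
For $a \in A^{0,1}(M)[[t]]$ and a complex $2$-form $\gamma \in
A^2(B)[[t]]$, put
$$
\Gamma = \gamma^{2,0} + t\gamma^{1,1} + t^2\gamma^{0,2}, \qquad
\Omega = \sigma + t\omega + t^2da + f^*\Gamma.
$$
The $(2,0)$-part $\sigma + f^*\gamma^{2,0}$ of $\Omega$ is
non-degenerate on $T^{1,0}$, because the operator
$\sigma^{-1}f^*\gamma^{2,0}$ has square zero by \eqref{lagr}. The
other parts of $\Omega$ are divisible by $t$. Hence the
$\Omega$-orthogonal $L$ of $T^{1,0}$ is the graph of a map
$\phi:T^{0,1} \to T^{1,0}$ divisible by $t$. Restriction to $L \cong
T^{0,1}$ is an algebra retraction $r$ from all forms onto
$A(M)[[t]]$, and on $A(M)[[t]]$ we have $r \circ d = \db + \phi = D$.
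The form $\Omega - r(\Omega)$ is annihilated by $L$. So it lies in
the square of the ideal $\ker r$, and its differential lies in $\ker
r$. This gives
\begin{equation}\label{dr}
D\,r(\Omega) = r(d\Omega).
\end{equation}
We will choose $a$ and $\gamma$ so that $r(\Omega) = 0$ and $d\Omega =
0$. Then $L$ is the kernel of a closed form. It is therefore
involutive, and $D^2 = 0$.

Since $H_\xi$ has type $(1,0)$, we have $r(H_\xi \ctr \Omega) = 0$. By
\eqref{lagr}, this reads
\begin{equation}\label{rho}
r(f^*\xi) = t\rho(\xi), \qquad \text{where } \rho(\xi) = -H_\xi \ctr
(\omega + t\,\partial a).
\end{equation}
Extend $\rho$ to an algebra map, equal to $f^*$ on $(0,q)$-forms. Then
$\rho \equiv \rho_0 \bmod t$, and $r \circ f^* = t^p\rho$ on forms of
type $(p,q)$. In particular, $r(f^*\Gamma) = t^2\rho(\gamma)$.

Let $\Omega^\circ = \Omega - f^*\Gamma$, and let $L^\circ$, $r^\circ$
be the corresponding distribution and retraction. Take $\ell \in L$
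and $\ell^\circ \in L^\circ$ with the same $(0,1)$-part. For $w \in
T^{1,0}$ we have
$$
\sigma(\ell - \ell^\circ,w) = \Omega^\circ(\ell,w) =
-f^*\Gamma(\ell,w).
$$
So at each point, $\ell - \ell^\circ$ is a vector of the form
$H_\xi$. Such vectors are $\Omega^\circ$-orthogonal to $L^\circ$, and
also to each other by \eqref{lagr}. Hence $r(\Omega^\circ) =
r^\circ(\Omega^\circ)$. The components of $\Omega^\circ$ are $\sigma$,
$t(\omega + t\,\partial a)$ and $t^2\db a$. We conclude that
$r(\Omega) = t^2x'$, where
$$
x' = \db a + Q(\omega + t\,\partial a) + \rho(\gamma),
$$
and $Q$ is the quadratic map from $(1,1)$-forms to $(0,2)$-forms
given, up to a constant, by contraction with $\sigma^{-1}$.

Put $x = \db\gamma + t\,\partial\gamma$. Then $d\Gamma = \sum_p
t^{2-p}x^{p,3-p}$, so that $r(d\Omega) = t^2\rho(x)$. Using
\eqref{dr}, we obtain for all $a$ and $\gamma$ the identities
\begin{equation}\label{ids}
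(\db + t\,\partial)x = 0, \qquad Dx' = \rho(x).
\end{equation}
We have to solve $x = 0$ and $x' = 0$. Start with $a = 0$ and $\gamma
= 0$. Assume that $x$ and $x'$ are divisible by $t^k$ for some $k \geq
0$, and let $x_k$, $x'_k$ be their coefficients at $t^k$. By
\eqref{ids}, we have $\db x_k = 0$ and $\db x'_k = \rho_0(x_k)$.
Lemmas~\ref{mats} and \ref{cone} give forms $z$, $z'$ with $x_k = \db
z$ and $x'_k = \rho_0(z) + \db z'$. Replace $(\gamma,a)$ with $(\gamma
- t^kz,\, a - t^kz')$. Apart from $\db\gamma$, $\db a$ and
$\rho_0(\gamma)$, every term in $x$ and $x'$ which contains an unknown
carries a factor of $t$. Hence the new $x$ and $x'$ are divisible by
$t^{k+1}$, and the process converges to a solution. The formula for
$\kappa$ is \eqref{rho} modulo $t^2$.
\end{proof}

For the rest of this section we fix $\nu$, and we replace $B$ with a
connected relatively compact open subset. Then $\PP$ and $\K$ have
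models, which we denote by $(E,\alpha_0)$ and $(G,\beta_0)$.

\begin{lemma}\label{transport}
There exist a deformation $\mu$ of $Y$ and a quantization $\alpha$ of
$\PP$ over $\mu \boxtimes \nu$.
\end{lemma}

\begin{proof}
For an arbitrary $\mu \in t\,\CC^2(Y)[[t]]$, the failure of the axioms
of a deformation is measured by $x = d\mu + \frac{1}{2}[\mu,\mu] \in
\CC^3(Y)[[t]]$, and we have $dx + [\mu,x] = 0$. The product, the
operator $D$ and the curvature of $\mu \boxtimes \nu$ still make
sense. So does $x' = F(\alpha)$, for any lifting $\alpha$ of
$\alpha_0$.

Start with $\mu = 0$ and $\alpha = \alpha_0$. Assume that $x$ and $x'$
are divisible by $t^k$ for some $k \geq 1$, with coefficients $x_k$,
$x'_k$ at $t^k$. Then $dx_k = 0$. Since $\nu$ is a deformation, the
failure of the axioms for $\mu \boxtimes \nu$ is equal to $t^kx_k$
modulo $t^{k+1}$. The left-hand side of \eqref{bianchi} is this
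failure evaluated on $\alpha$ in all arguments. Therefore
$$
\db x'_k + [\alpha_0,x'_k] = \chi(x_k).
$$
Adding $t^k(z,z')$ to $(\mu,\alpha)$ adds $(dz,\, \chi(z) + \db z' +
[\alpha_0,z'])$ to $(x_k,x'_k)$. By Lemmas~\ref{char} and \ref{cone},
we can make both coefficients vanish and continue.
\end{proof}

\begin{lemma}\label{nondeg}
The deformation $\mu$ is symplectic.
\end{lemma}

\begin{proof}
Write $\mu = tc + \dots$, and let $\pi$ be the Poisson bivector of
$\mu$. Put $u = \kappa \ctr \At(\PP) \in \Ext^2(\PP,\PP)$. The equation
$F(\alpha) = 0$, taken modulo $t^2$, says that $\chi(c)$ represents
$\pm u$. Represent the class of $c$ through \eqref{hkr}, and restrict
to $\{y\} \times M$. The components of $c$ in $H^1(Y,T_Y)$ and
$H^2(Y,\calo_Y)$ restrict to zero. So $u_y \in \Ext^2(\PP_y,\PP_y)$ is
a non-zero constant times the image of $\pi(y)$ under the algebra map
\begin{equation}\label{ks}
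\Lambda^*T_yY = \Ext^*(\calo_y,\calo_y) \to \Ext^*(\PP_y,\PP_y).
\end{equation}
It is thus enough to show that $u_y^g \neq 0$ for every $y \in Y$.

Since $\PP_y$ has compact support, the trace $\tr(u_y^g)$ is defined
in $H^{2g}_c(M,\calo_M)$. Put
$$
\tau(y) = \int_M \tr(u_y^g) \wedge \sigma^g.
$$
The traces are restrictions of the single class $\tr(u^g) \in
H^{2g}_{Y \times_B M}(Y \times M,\calo)$. This class can be
represented by a smooth $\db$-closed form whose support is proper
over $Y$. Hence $\tau$ is a continuous function on $Y$.

Now take $y$ such that $\PP_y$ is a line bundle on a smooth fiber $T$,
and let $N \cong \Omega^1_T$ be the normal bundle of $T$. We have the
multiplicative spectral sequence
$$
H^p(T,\Lambda^qN) \Rightarrow \Ext^{p+q}(\PP_y,\PP_y).
$$
The class $u_y$ vanishes locally on $M$, because the class of $\kappa$
does. The Atiyah class induces on $T_M$ the natural projection to
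${\mathcal E}xt^1(\PP_y,\PP_y) = N$, up to sign. So the leading term
of $u_y$ is the image of $\pm\kappa$ in $H^1(T,N)$. By
Lemma~\ref{twistor}, this is $\pm[\omega|_T] \in H^1(T,\Omega^1_T)$.
Therefore $u_y^g = \pm[\omega|_T]^g$ in
$$
\Ext^{2g}(\PP_y,\PP_y) = H^g(T,\Lambda^gN) = H^g(T,\Omega^g_T).
$$
By the compatibility of Serre duality with the embedding $T \subset
M$, the functional which defines $\tau$ is the integral over $T$, up
to a non-zero universal constant. The number $\int_T\omega^g$ is
positive and does not depend on $T$. Thus $\tau$ is a non-zero
constant on a dense subset of $Y$, hence on all of $Y$.
\end{proof}

\begin{lemma}\label{quantK}
The kernel $\K$ has a quantization over $\mu \boxtimes \mu \boxtimes
\mu^\op$.
\end{lemma}

\begin{proof}
Put $S = Y \times Y$, with the deformation $\mu_S = \mu \boxtimes
\mu$. Denote the curvatures of $\mu_S$ and $\mu$ by $R_S$ and $R$.
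Let $\alpha_1$, $\alpha_2$ be the two pullbacks of $\alpha$ to $S
\times M$. Their entries share only the variables of $M$, and $\nu$
is commutative. So these entries commute in the graded sense, and
$$
\varepsilon = \alpha_1 \otimes 1 + 1 \otimes \alpha_2
$$
is a quantization of $\QQ = \PP_1 \otimes \PP_2$ over $\mu_S \boxtimes
\nu$.

Let $W = S \times Y \times M$, and let $p:W \to S \times M$ be the
projection. Consider the complex
$$
H = A\big(W,\Hom(E \otimes E,\, E \otimes G)\big)
$$
of morphisms from the model of $p^*\QQ$ to the model of $\PP \otimes
\K$. By adjunction, it computes $\Ext^*(\QQ,\PP \circ \K)$. Choose a
cocycle $\psi_0 \in H^0$ which represents the isomorphism
\eqref{defK}. Since $\PP$ is invertible, the map
\begin{equation}\label{qis}
A(S \times Y,\End G) \to H, \qquad z \mapsto z\psi_0
\end{equation}
is a quasiisomorphism.

On $W$ we use two products: the product $\star$ of $\mu_S \boxtimes
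\mu \boxtimes \nu$, and the product $\star'$ of $\mu_S \boxtimes
\mu^\op \boxtimes \nu$. They have the same derivation $D$. For any
lifting $\beta$ of $\beta_0$, define an operator on $H[[t]]$ by
$$
\DD\psi = D\psi + \alpha \star \psi + \beta \star' \psi -
(-1)^{\deg\psi}\,\psi \star \varepsilon.
$$
Here $\alpha$ multiplies the variables of $Y$ and $M$ from the left.
The matrix $\beta$ multiplies the variables of $S$ from the left and
those of $Y$ from the right. The matrix $\varepsilon$ multiplies the
variables of $S$ and $M$ from the right. The three matrices act on
different tensor factors, so the last three terms of $\DD$
anticommute pairwise. Let $F(\beta)$ be computed for $\mu_S \boxtimes
\mu^\op$, whose curvature is $R_S - R$. Since $F(\alpha) = 0$ and
$F(\varepsilon) = 0$, we get
\begin{align*}
\DD^2\psi &= [R_S + R,\psi]_\star - R \star \psi + (F(\beta) - R_S + R)
\star' \psi + \psi \star R_S\\
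&= F(\beta) \star' \psi.
\end{align*}

We solve the equations $F(\beta) = 0$ and $\DD\psi = 0$ together,
starting from $(\beta_0,\psi_0)$. Assume that both left-hand sides
are divisible by $t^k$, $k \geq 1$, with coefficients $x_k$ and $x'_k$
at $t^k$. By \eqref{bianchi} we have $dx_k = 0$, and the formula for
$\DD^2$ gives $dx'_k = x_k\psi_0$. Adding $t^k(z,z')$ to
$(\beta,\psi)$ adds $(dz,\, z\psi_0 + dz')$ to $(x_k,x'_k)$. So
Lemma~\ref{cone}, applied to \eqref{qis}, provides the induction
step. The limit $\beta$ is the required quantization.
\end{proof}

We now turn to the vanishing theorem. For sheaves of algebras, the
vanishing of this kind is due to Baranovsky and Ginzburg, see
\cite[Section 0.2]{MSY2}. We first prove it in our language for zero
curvature, and then reduce the general case to this one.

\begin{lemma}\label{flat}
Let $X$ be a manifold of dimension $2d$ with a symplectic deformation
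such that $R = 0$. Then the sheaf $\A$ of smooth formal functions
killed by $D$ is a symplectic star algebra. If $\F \in D^b(X)$ is
supported on $S$ and has a quantization, then the class $v(\F) \cup
\exp\theta(\A) \in H^*_S(X,\C((t)))$ vanishes in degrees greater than
$2d$.
\end{lemma}

\begin{proof}
We have $D^2 = 0$. On a small polydisc $\Delta$, the Dolbeault lemma
allows us to conjugate $D$ to $\db$, order by order, by a series $1 +
tg_1 + \dots$ of differential operators in the holomorphic variables
with smooth coefficients. After this, $\db$ is a derivation of the
product, so the product has holomorphic coefficients. This proves the
first claim.

Let $(G,\beta)$ be a quantization of $\F$. The sheaves of $G$-valued
formal $(0,q)$-forms, with the differential $D + \beta \star (-)$, form
a complex $\N$ of right $\A$-modules. It has no $t$-torsion, and
$\N/t\N \cong \F$. We claim that $\N$ is perfect and supported on $S$.

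On a small polydisc $\Delta$, choose a bounded complex $(G',\beta'_0)$
of free $\calo$-modules of finite rank and a quasiisomorphism $\psi_0$
from it to $\N/t\N$. Outside $S$ we take $G' = 0$. We look for a
lifting $\beta'$ of $\beta'_0$ with entries in $\A(\Delta)$, and a
lifting $\psi$ of $\psi_0$, such that
$$
\beta' \star \beta' = 0, \qquad D\psi + \beta \star \psi - \psi \star
\beta' = 0.
$$
These equations are solved as in the proof of Lemma~\ref{quantK}, by
applying Lemma~\ref{cone} to the quasiisomorphism
$$
\calo(\Delta) \otimes \End G' \to A(\Delta,\Hom(G',G)), \qquad z
\mapsto -\psi_0z.
$$
On sections over any smaller polydisc, $\psi$ is a map of complexes of
complete $\C[[t]]$-modules without torsion, and it is a
quasiisomorphism modulo $t$. So it is a quasiisomorphism, and the
claim follows.

Fix $s \geq 1$. Let $X' = X \times \C^{2s}$, with projection $p:X' \to
X$. Let $\A'$ be the external product of $\A$ and the Moyal algebra,
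and put $\N' = p^{-1}\N \otimes_{p^{-1}\A} \A'$. The image of
$\eu(\N')$ in the cohomology of $C_\bullet(\A'[t^{-1}])$ is the image
of $\eu(\N)$ under the map of complexes
$$
p^{-1}C_\bullet(\A) \to C_\bullet(\A'[t^{-1}]).
$$
This map is homotopic to zero. Indeed, take linear functions $w$,
$\zeta$ on $\C^{2s}$ with $[w,\zeta]_\star = t$. They commute with
$p^{-1}\A$, and the chain $t^{-1}w \otimes \zeta$ has boundary $1$. The
shuffle product with this chain is a homotopy.

By Theorem~\ref{bnt} for $X'$, the component of degree $2d+2s$ of the
class $p^*(v(\F) \cup \exp\theta(\A))$ is zero. Since $p^*$ is an
isomorphism and $s \geq 1$ is arbitrary, we are done.
\end{proof}

\begin{lemma}\label{vanish}
There exists a class $\theta \in H^2(Y,\C((t)))$ such that $v(\K) \cup
\exp(\delta\theta)$ vanishes in degrees greater than $6g$.
\end{lemma}

\begin{proof}
Choose a smooth embedding $e:Y \to \R^n \subset \C^n$. Its graph is a
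closed totally real submanifold of $Y \times \C^n$, so it has a Stein
open neighborhood $V_1$ by \cite{HW}. Let $w$, $\zeta$ be the
coordinates on $\C^n \times \C^n$. Restrict the external product of
$\mu$ and the Moyal deformation to the Stein manifold $V_1 \times
\C^n$. The result is symplectic by Lemma~\ref{nondeg}.

For any $(0,1)$-form $a$ divisible by $t$, we obtain a new deformation
with the same product by putting
$$
D_a = D + [a,-]_\star, \qquad R_a = R + Da + a \star a.
$$
Quantizations over the two deformations correspond to each other by
$\alpha \mapsto \alpha - a$. On the opposite deformation, the same
change is made by the form $-a$. Since $D_aR_a = 0$, the lowest
coefficient of $R_a$ is a $\db$-closed $(0,2)$-form. On a Stein
manifold it is exact. So we can choose $a$, order by order, in such a
way that $R_a = 0$.

Shrink $V_1$ to a tube $V = \{(y,w) : |w - e(y)| < \epsilon(y)\}$, and
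put $X = V \times \C^n$. By Lemma~\ref{flat}, the deformation we have
constructed gives a symplectic star algebra $\A$ on $X$. The
projection $X \to Y$ is a homotopy equivalence. Let $\theta$ be the
class on $Y$ whose pullback is $\theta(\A)$.

Take the quantization of $\K$ given by Lemma~\ref{quantK}. Form its
external product with the Koszul complex of the $3n$ coordinates
$\zeta$, which commute for the Moyal product, and restrict it to $X^3$.
After subtracting $a_1 + a_2 - a_3$, we get a quantization over a
deformation with zero curvature. The corresponding star algebra is $\A
\boxtimes \A \boxtimes \A^\op$, and its class is the pullback of
$\delta\theta$. The object being quantized is $i_*p^*\K$, where $p:V^3
\to Y^3$ is the projection and $i:V^3 \to X^3$ is the embedding $\zeta
= 0$.

The normal bundle of $i$ and the relative tangent bundle of $p$ are
trivial. So the Thom isomorphism
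$$
H^j_Z(Y^3) \cong H^{j+6n}_{i(p^{-1}Z)}(X^3)
$$
takes $v(\K)$ to $v(i_*p^*\K)$. Since $\dim X^3 = 6g + 6n$, the claim
follows from Lemma~\ref{flat}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Over a connected relatively compact open subset of the base, take the
class $\theta$ of Lemma~\ref{vanish}. The class $v(\K) \cup
\exp(\delta\theta)$ vanishes in degrees greater than $6g$. By (C), it
also vanishes in degrees less than $6g$, and its component of degree
$6g$ is $[\K]$. Hence $v(\K) = [\K] \cup \exp(-\delta\theta)$, and
Lemma~\ref{redu} applies.
\end{proof}

\section{Applications.}

We return to an arbitrary base $B$. No symplectic form on $Y$ is given
in (B), but the proof has produced one.

\begin{theorem}\label{dual}
Assume {\rm (A)} and {\rm (B)}. Then $Y$ carries a holomorphic
symplectic form for which the general fiber of $f^\vee$ is Lagrangian.
\end{theorem}

\begin{proof}
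Lemmas~\ref{twistor}, \ref{transport} and \ref{nondeg} do not use (C).
Over each connected relatively compact open subset of $B$, they give a
non-degenerate Poisson bivector $\pi$. By Lemma~\ref{char}, it is
determined by the class of $\kappa$, which is defined on all of $M$.
So these bivectors glue together.

Let $y$ be a general point, and use the notation of the proof of
Lemma~\ref{nondeg}. The composition of \eqref{ks} with the map to
$H^0(T,\Lambda^*N) = \Lambda^*T_{f^\vee(y)}B$ is, up to sign, the
exterior power of $df^\vee$. Since $u_y$ vanishes locally on $M$, we
get $df^\vee(\pi(y)) = 0$. Thus the general fiber of $f^\vee$ is
coisotropic, and its dimension is $g$.
\end{proof}

Now assume (C) as well, and let $q_i:Y^3 \to Y$ be the projections.
The cycle of $\K$ defines a {\em Pontryagin product}
$$
a * b = q_{3*}\big([\K] \cup q_1^*a \cup q_2^*b\big)
$$
on $H^*(Y,\Q)$, homogeneous of degree $-2g$. Let $\Phi(a) =
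p_{M*}(v(\PP) \cup p_Y^*a)$ be the cohomological Fourier--Mukai
transform. Both direct images are defined, since the supports are
proper over the targets. With $\lambda$ as in Theorem~\ref{main}, put
$$
{\mathfrak F}(a) = \td(T_M)^{-1/2} \cup \Phi(e^{-\lambda} \cup a).
$$

\begin{theorem}\label{pontr}
The map ${\mathfrak F}:H^*(Y,\Q) \to H^*(M,\Q)$ is bijective, and
$$
{\mathfrak F}(a * b) = {\mathfrak F}(a) \cup {\mathfrak F}(b).
$$
In particular, the Pontryagin product is associative, and the
subspaces ${\mathfrak F}(H^{2g+k}(Y,\Q))$ form a multiplicative
grading of the ring $H^*(M,\Q)$.
\end{theorem}

\begin{proof}
By the Riemann--Roch theorem \cite{L}, Mukai vectors turn composition
of kernels into composition of correspondences. Hence $\Phi$ is
bijective. We also have $v(\PP_1 \otimes \PP_2) = v(\PP)_1 \cup
v(\PP)_2 \cup \td(T_M)^{-1/2}$, where the subscripts denote pullbacks.
So \eqref{defK} gives
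$$
\Phi\big(q_{3*}(v(\K) \cup q_1^*a' \cup q_2^*b')\big) =
\td(T_M)^{-1/2} \cup \Phi(a') \cup \Phi(b').
$$
Take $a' = e^{-\lambda}a$ and $b' = e^{-\lambda}b$. By
Theorem~\ref{main}, the left-hand side is $\Phi(e^{-\lambda}(a * b))$.
Multiplying by $\td(T_M)^{-1/2}$ gives the formula.
\end{proof}

For a dualizable abelian fibration, the corresponding statement at the
level of sheaves is \cite[Theorem 0.6]{MSY2}: convolution purity gives
a multiplicative decomposition of $Rf_*\Q_M$. By Theorem~\ref{main},
its hypothesis holds whenever the fibration is Lagrangian.

The index theorem takes values in cohomology, and our argument says
nothing about rational equivalence. We leave the following open.

\begin{question}
Assume that $M$, $Y$ and $\PP$ are algebraic. Does the equality of
Theorem~\ref{main} hold in the rational Chow group of $Z$, for some
rational divisor class $\lambda$ on $Y$?
\end{question}

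\end{document}
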